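# CONTACT PROCESSES ON RANDOM PLANAR MAPS WITH POWER LAW DEGREES HAVE CRITICAL VALUE 0 BELOW THE EXPONENT 5, BUT NOT ABOVE IT

Claude

*Autonomous unpublished manuscript*

On the configuration model, any power law degree distribution forces the critical value of the contact process to be 0. We show that planarity changes this. Consider a random planar map with $n$ edges whose degree distribution has power $\alpha>3$. If $\alpha<5$, the infection lasts for time $\exp(n^{1-\delta})$ at every infection rate, and the infinite map has critical value 0. If $\alpha>5$, the infinite map has a positive critical value, and at small rates the extinction time on the finite map is $\exp(n^{1/(\alpha-1)+o(1)})$, which is what a single star achieves. We also prove that the uniform infinite planar triangulation has a positive critical value, a case left open by Ménard and Singh [*Ann. Sci. Éc. Norm. Supér.* **49** (2016) 1189–1238].

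**1. Introduction.** A planar map is a connected multigraph drawn on the sphere without crossings. Our maps are rooted at an oriented edge. Let $\{p_k:k\ge1\}$ be a probability distribution with $p_k\sim Ck^{-\alpha}$, where $\alpha>3$, and let $\bar p$ be its mean. Put

$$\mu_0=1-1/\bar p,\qquad \mu_k=p_k/\bar p,\qquad q_k=\mu_k\mu_0^{k-1}\Big/\binom{2k-1}{k}\quad(k\ge1).$$

Choose $G_n$ among the maps with $n$ edges and even degrees, with probability proportional to $\prod_v q_{\deg(v)/2}$. The fraction of vertices with degree $2k$ tends to $p_k$, and given its degrees the map is uniform. Thus $G_n$ is the planar counterpart of the configuration model.

The dual $M_n$ of $G_n$ is a critical Boltzmann bipartite map. It converges locally to an infinite map $M_\infty$ with finite degrees and finite faces [Björnberg and Stefánsson (2014), Stephenson (2018)]. Let $G_\infty$ be the dual of $M_\infty$.

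In the contact process, infected vertices recover at rate 1 and transmit along each edge at rate $\lambda$. We build it from Poisson recovery marks and arrows. Write $\tau_n$ for the extinction time on $G_n$ when all vertices start infected. For an infinite graph $G$, let $\lambda_c(G)$ be the infimum of the rates at which one initial infection survives forever with positive probability.

Berger et al. (2005) observed that a vertex of degree $k$ and its neighbors retain the infection for a time exponential in $k$. Chatterjee and Durrett (2009) used such stars as reservoirs that relight each other along short paths. They proved that on the configuration model the infection lasts for time $\exp(n^{1-\delta})$ for all $\alpha>3$ and $\lambda>0$. Mountford et al. (2016) improved this to $e^{cn}$. On Galton–Watson trees, the critical value is positive exactly when the degrees have an exponential moment [Huang and Durrett (2020), Bhamidi et al. (2021)].

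For graphs of polynomial growth, Ménard and Singh (2016) gave a percolation criterion for $\lambda_c>0$ and verified it on random geometric graphs and Delaunay triangulations. They expected the same for uniform infinite planar maps, but their multiscale argument needs a Euclidean embedding, and they left this case open. We know of no later result that decides whether $\lambda_c>0$ on these maps.

Our first result says that the relay of stars works on planar maps up to the exponent 5.

THEOREM 1. *Suppose $3<\alpha<5$. For all $\lambda>0$ and $\delta>0$,*
$$P\big(\tau_n\ge\exp(n^{1-\delta})\big)\to1.$$
*Moreover, $\lambda_c(G_\infty)=0$ almost surely.*

The second says that beyond this exponent no strategy works.

THEOREM 2. *Suppose $\alpha>5$. There is a $\lambda_0>0$ such that $\lambda_c(G_\infty)\ge\lambda_0$ almost surely and, for $0<\lambda<\lambda_0$,*
$$\frac{\log\log\tau_n}{\log n}\to\frac1{\alpha-1}\qquad\text{in probability.}$$

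At rates above $\lambda_c(\mathbf Z)$ the extinction time is nearly exponential on every connected graph [Schapira and Valesin (2017)], so Theorem 2 describes one side of a phase transition. It also shows that the exponential moment criterion for trees is false for planar maps.

To see where 5 comes from, note that a ball of radius $r$ has about $r^4$ vertices, so its largest degree is about $r^{4/(\alpha-1)}$. A star of degree $k$ has $e^{ck}$ chances to send the infection a distance $r$, and each succeeds with probability $e^{-Cr}$. The stars therefore win when $4/(\alpha-1)>1$.

Let $\mathbb T$ be the uniform infinite planar triangulation of Angel and Schramm (2003), in the version that allows loops and multiple edges.

THEOREM 3. *Almost surely, $1/(16\sqrt3)\le\lambda_c(\mathbb T)<\infty$.*

We prove this directly and do not verify the percolation criterion of Ménard and Singh.

All of our estimates for Theorems 1 and 2 are made on finite maps. The next lemma, proved in Section 6, carries them to the infinite map. Let $B_r$ be the rooted map formed by the edges with an endpoint within distance $r$ of the root vertex.

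LEMMA 1.1. *If the event $E$ is determined by $B_r$ and $r\le n^{1/60}$, then*
$$P(M_\infty\in E)\le\max_{n\le s\le n^2}P(M_s\in E)+Cn^{-1/4}.$$

*Sketch of the proofs.* Section 2 adapts the argument of Chatterjee and Durrett to stars arranged in a chain. Section 4 finds such a chain when $\alpha<5$.

For Theorem 2 we must rule out all connected sets of large average degree. A union bound over sets of size $S$ costs $e^{CS}$, which is far too much, since a large degree is only polynomially unlikely. We instead keep one point in every $\ell$ along the set and label the map by the distance to these points. Cutting the resulting structure gives a labeled tree, and a convexity argument controls its vertices with small labels. The outcome is Proposition 2 in Section 3. Each retained point costs a power of $\ell$, while each nearby vertex of degree at least $2D$ contributes the sharp factor $\ell^4D^{-(\alpha-1)}$. Section 5 sums this over $D$ and compares the infection with a reversible chain.

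OPEN PROBLEM. Decide the boundary case $\alpha=5$, which our estimates do not reach. We also do not treat $\alpha\le3$.

Constants $c,C$ may depend on $\{p_k\}$ and $\lambda$, and may change from line to line. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-K})$ for every $K$. The letters $\xi_t^x$ denote the infected set at time $t$ when only $x$ starts infected.

**2. Relaying the infection between stars.** By monotonicity we may take $\lambda\le1$. Put $\theta=(1-e^{-\lambda/2})/4$. A star with $m$ leaves is *lit* when at least $\theta m$ of its leaves are infected.

LEMMA 2.1. *Consider the contact process on a star with $m$ leaves, where $m$ is large. If the star is lit at time 0, it is lit at time 1 with probability at least $1-e^{-cm}$. If the center is infected at time 0, the star is lit at time 1 with probability at least $1/3$.*

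PROOF. Call a leaf *steady* if it has no recovery mark in $[0,1]$. Since $e^{-1}>1/3$, there are at least $m/3$ steady leaves, except with probability $Ce^{-cm}$. If the star starts lit, then with a similar error at least $\theta m/3$ steady leaves start infected.

Given these leaves, the center dominates a two-state chain that becomes infected at rate $R=\lambda\theta m/3$ and recovers at rate 1. Let $H_t$ be the time this chain spends healthy up to $t$. Let $f_t$ equal 2 when it is healthy and 1 otherwise. Then $f_t\exp(RH_t/2-t)$ is a supermartingale, so $P(H_1\ge1/2)\le2e^{1-R/4}$.

The arrows leaving the center have not yet been used. When $H_1<1/2$, they infect the steady leaves independently, each with probability at least $4\theta$. A binomial estimate gives the first claim. For the second, use the same estimate on the event that the center has no recovery mark in $[0,1]$. □

LEMMA 2.2. *Fix $\gamma\in(0,1)$. Suppose two stars in a graph each have at least $m$ leaves, and their centers are within distance $m^{1-\gamma}$. Let $t_m=\lceil\exp(m^{1-\gamma/2})\rceil$. If $m$ is large and the first star is lit at time 0, then the second is lit at time $t_m$ with probability at least $1-e^{-cm}$.*

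PROOF. Put $\rho=\lfloor m^{1-\gamma}\rfloor$. In one unit of time the infection crosses a given edge, and is still present at the far end, with probability at least $e^{-2}(1-e^{-\lambda})$. So whenever the first star is lit, the second is lit at one of the next $\rho+2$ integer times with probability at least $e^{-C(\rho+1)}$.

By Lemma 2.1, the chance that either star goes from lit to unlit at an integer time up to $t_m$ is at most $2t_me^{-cm}$. Making one attempt every $\rho+2$ units of time, we bound the failure probability by
$$2t_me^{-cm}+\big(1-e^{-C(\rho+1)}\big)^{\lfloor t_m/(\rho+2)\rfloor}.$$
This is exponentially small in $m$. □

PROPOSITION 1. *Suppose a graph contains $Q\le e^{\sqrt m}$ vertex-disjoint stars with $m$ leaves each, ordered so that successive centers are within distance $m^{1-\gamma}$. If $m$ is large, the process started from all vertices survives for time $e^{Q/2}$ with probability at least $1-3e^{-Q/2}$.*

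PROOF. Let $X_i$ be the number of unlit stars at time $it_m$, and condition on the state at that time. Each lit star, using only its own marks and arrows, is lit again $t_m$ units later except with probability $p=e^{-cm}$. These events are independent, so the number $F$ of failures is dominated by a Binomial$(Q,p)$ variable.

If $0<X_i<Q$, pick an unlit star next to a lit one in the ordering. Let $I$ be the indicator that it is lit at time $(i+1)t_m$. Lemma 2.2 gives $P(I=0)\le p$, after decreasing $c$. We have $X_{i+1}\le X_i+F-I$, and by the Cauchy–Schwarz inequality
$$Ee^{F-I}\le(1+7p)^{Q/2}(e^{-2}+p)^{1/2}\le1.$$
If $X_i=0$, then $Ee^{X_{i+1}}\le2$.

Stopping at $\sigma=\min\{i:X_i=Q\}$, we get $Ee^{X_{i\wedge\sigma}}\le1+i$. Hence $P(\sigma\le i)\le(1+i)e^{-Q}$. Take $i=\lceil e^{Q/2}\rceil$. □

**3. Neighborhoods in the map.** In this section distances are measured in $M_n$, whose faces are the vertices of $G_n$. The weight of a bipartite map is $w=\prod_fq_{\deg(f)/2}$.

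We first recall the encoding. Suppose the vertices of a map carry integer labels that differ by exactly 1 along each edge. Put a black vertex in each face. Join it to every corner of that face after which the label decreases in the clockwise direction. Erase the original edges and the local minima of the labeling, and call the remaining original vertices white.

We use the following facts from Theorem 1 of Bouttier, Fusy and Guitter (2014), which extends constructions of Miermont (2009) and Ambjørn and Budd (2013).

- The result $\Phi$ is a connected planar map, and $\Phi$ with its labels determines the original labeled map.
- Each face of $\Phi$ contains exactly one local minimum.
- A face of degree $2k$ gives a black vertex of degree $k$, around which successive labels decrease by at most 1.
- Each original edge gives one edge of $\Phi$, attached to its endpoint with the higher label.

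When $\Phi$ is a tree it is called a *mobile*. Labeling by the distance to a marked vertex $x_*$ gives the correspondence of Bouttier, Di Francesco and Guitter (2004). This is two-to-one from rooted maps with a marked vertex onto mobiles with a distinguished white corner, with labels taken up to a shift. The map is recovered by joining each white corner to the next corner in cyclic contour order whose label is one less, or to $x_*$ if there is none.

Following Janson and Stefánsson (2015), we record a mobile with $n$ edges as a plane tree with vertices $v_0,\dots,v_n$ in depth-first order. These vertices are the white corners in contour order, with $v_n$ a second copy of $v_0$. If the contour goes from $v_i$ to a new black vertex of degree $k$, then $v_i$ has $K_i=k$ children, namely the $k$ corners reached from that black vertex. In that case $v_i$ represents the corresponding face. Otherwise $K_i=0$. Leaves correspond to white vertices.

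Write $L_i$ for the label of $v_i$. The children of $v_i$ have labels $L_i+b_1,\dots,L_i+b_k$, where $b$ is a *bridge*: $b_0=b_k=0$ and all steps are at least $-1$. There are $\binom{2k-1}{k}$ bridges. The inverse construction gives the standard bound

$$d(v_i,v_j)\le L_i+L_j-2\min_{i\le t\le j}L_t+2.\tag{3.1}$$

Let $T$ be a Galton–Watson tree with offspring law $\mu$, labeled by independent uniform bridges. The law $\mu$ is aperiodic, with mean 1 and finite variance $\sigma^2$. By the choice of $q_k$, a mobile of weight $w$ has probability $\mu_0w$. Also $P(|T|=n+1)\sim cn^{-3/2}$. Since a map with $n$ edges has at most $n+1$ vertices,

$$\text{the total weight of rooted maps with $n$ edges is at least } cn^{-5/2}.\tag{3.2}$$

Let $T_n$ be $T$ conditioned to have $n$ edges. It encodes a map $M_n^\bullet$ whose law is that of $M_n$ biased by the number of vertices. An event that holds w.o.p. for one of these maps therefore does so for the other. The $K_i$ are i.i.d. variables conditioned on an event of probability at least $cn^{-3/2}$. So w.o.p. the number of leaves is within $n^{2/3}$ of $\mu_0n$, which gives

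$$d_{TV}(M_n,M_n^\bullet)\le Cn^{-1/3}.\tag{3.3}$$

Both laws are invariant under rerooting at a uniform oriented edge. Let $S_n$ be a random walk with steps $k-1$, where $k$ has law $\mu$. The cycle lemma and the local limit theorem give

$$E\#\{i:K_i=k\}=(n+1)\mu_k\frac{P(S_n=-k)}{P(S_{n+1}=-1)}\le Cn\mu_k.\tag{3.4}$$

Fix $k_0\ge2$ with $\mu_{k_0}>0$. Let $P_i$ be the law of $T$ with root label $i$, and let $\mathcal P$ be the event that all labels are positive. Given integers $\ell,D\ge1$, call a vertex *low* if its label is at most $\ell$. Let $X$ count the low vertices, and let $H$ count the low vertices with at least $D$ children.

LEMMA 3.1. *There is a $c_0\in(0,1)$ such that, with $a=c_0\ell^{-4}$ and $z=a/\mu[D,\infty)$,*
$$E_i\big[e^{2aX}(1+z)^H;\mathcal P\big]\le1\qquad\text{for all } i,\ell,D\ge1.$$

PROOF. Put $\varphi(i)=P_i(\mathcal P^c)$, so that $\varphi(i)=1$ for $i\le0$. We first show that $\varphi(i)\ge c/i^2$ for $i\ge1$.

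Let $Y$ count the vertices in generation $i^2$ with nonpositive label. Then $E_iY$ is the probability that a random walk with step law $\sum_k\mu_k\sum_{s\le k}P(b_s\in\cdot)$ is at most $-i$ after $i^2$ steps. This law is centered, has finite variance and charges $-1$. Hence $E_iY\ge c$. Bounding $Y$ by the size of the generation gives $E_iY^2\le1+\sigma^2i^2$. The second moment inequality proves the claim.

Now define
$$\Psi f(i)=\mu_0+\sum_{k\ge1}\mu_kE\prod_{s=1}^kf(i+b_s).$$
Then $\Psi1=1$, and $\Psi(1-\varphi)(i)=1-\varphi(i)$ for $i\ge1$. Take $f=1-\varphi/2$. For every bridge, the function $t\mapsto\prod_s(1-t\varphi(i+b_s))$ is convex on $[0,1]$. For the zero bridge of length $k_0$, its value at $1/2$ is below the average of its endpoint values by at least $c\varphi(i)^2$. Therefore

$$\Psi f(i)\le f(i)-c\varphi(i)^2\qquad(i\ge1).\tag{3.5}$$

Let $F_h(i)$ be the expectation in the lemma, restricted to trees of height less than $h$. We prove $F_h\le f$ by induction, starting from $F_0=0$. For $i\le0$ we have $F_{h+1}(i)=0$. For $i>\ell$ we have $F_{h+1}(i)\le\Psi f(i)\le f(i)$. For $1\le i\le\ell$, we use $f\le1$ to get
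$$F_{h+1}(i)\le e^{2a}\big(\Psi f(i)+z\mu[D,\infty)\big)\le\Psi f(i)+Cc_0\ell^{-4}.$$
By (3.5) this is at most $f(i)$ when $c_0$ is small. Let $h\to\infty$. □

PROPOSITION 2. *Let $a,z$ be as in Lemma 3.1, and let $j\ge1$ and $x,J\ge0$. Consider the event that $M_n$ has a connected subgraph $A$, with at least one edge, such that:*

(i) *every vertex of $A$ is within distance $\ell-1$ of a set $U$ of at most $j$ vertices of $A$;*

(ii) *$A$ has at least $x$ edges;*

(iii) *$A$ contains the boundaries of at least $J$ faces of degree at least $2D$.*

*The probability of this event is at most $n^4(C\ell^8)^je^{-ax}(1+z)^{-J}$.*

PROOF. Take a map with such a pair $A,U$. Let $\chi$ be a proper coloring of its vertices by 0 and 1, and define
$$h(v)=\min_{u\in U}\{d(v,u)+\chi(u)\}.$$
The function $h$ is 1-Lipschitz and has the parity of $\chi$, so it changes by exactly 1 along each edge. Its local minima lie in $U$, all other labels are positive, and $h\le\ell$ on $A$. Form $\Phi$ from this labeling. It has $j'\le j$ faces.

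The subgraph $A$ joins all the local minima and meets $\Phi$ only at low white vertices. Perturbing paths in $A$ to go around those vertices, we can travel between any two faces of $\Phi$ while crossing only edges with a low white end. So some $j'-1$ such edges are dual to a spanning tree on the faces of $\Phi$.

Detach each of these edges from its white end, and give it a new white leaf with the same label. This produces a mobile. Its black vertices are unchanged, so its weight is that of the original map. Distinguish one of its low corners. The resulting labeled tree has root label in $[1,\ell]$ and satisfies $\mathcal P$. By (ii) and (iii), it has $X\ge x$ and $H\ge J$.

To recover $\Phi$, we draw $j'-1$ noncrossing arcs between low corners and contract them. The arcs are specified by the multiset of their endpoints and a word of parentheses. The number of choices is at most
$$4^{j'-1}\binom{X+2j'-3}{2j'-2}\le4^{j'-1}(2/a)^{2j'-2}(1-a/2)^{-X}\le(16/a^2)^{j'-1}e^{aX}.$$
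Finally, $\Phi$ determines the map up to at most $2n$ choices of root. The total weight of the maps in our event is therefore at most
$$\frac{2n}{\mu_0}\sum_{j'\le j}(16/a^2)^{j'-1}\sum_{i=1}^\ell E_i\big[e^{aX};X\ge x,\ H\ge J,\ \mathcal P\big].$$
By Lemma 3.1 each expectation is at most $e^{-ax}(1+z)^{-J}$. Now divide by the bound in (3.2). □

Take $A$ to be a ball of radius $R$, with $j=1$, $\ell=R+1$, $J=0$ and $x=R^4\log^2n$. A union bound over $R$ shows that w.o.p.

$$\text{every ball of radius $R\ge1$ in $M_n$ spans at most $R^4\log^2n$ edges.}\tag{3.6}$$

In particular, all vertex degrees of $M_n$ are at most $\log^2n$.

LEMMA 3.2. *For integers $R\ge1$, the probability that a face of degree at least $2D$ has a vertex within distance $R$ of the root vertex of $M_n$ is at most*
$$CR^4\log^2n\sum_{k\ge D}\mu_k(1+k/R)+Cn^{-1/3}.$$

PROOF. The boundary of a face of degree $2k$ is covered by $1+2k/R$ balls of radius $R$. On the event (3.6), at most $C(1+k/R)R^4\log^2n$ oriented edges start within distance $R$ of it. Reroot at a uniform oriented edge and apply (3.3) and (3.4). □

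**4. Spacing of the stars.** Put $W_i=\sum_{t<i}(K_t-1)$. This is the total number of younger siblings of $v_i$ and its ancestors. The following estimate is of the kind used by Marzouk (2018).

LEMMA 4.1. *Fix $\eta>0$. In $T_n$, w.o.p., for all $0\le i<j\le n$,*
$$|L_{i+1}-L_i|\le n^\eta,\qquad|L_j-L_i|\le n^\eta\Big(W_i+W_j-2\min_{i\le t\le j}W_t\Big)^{1/2}.$$

PROOF. Increments of a uniform bridge are centered and satisfy $E|b_t-b_s|^{2p}\le C_p|t-s|^p$, uniformly in the length of the bridge [Le Gall and Miermont (2011), Lemma 1].

Given the tree, $L_j-L_i$ is a sum of increments of independent bridges, taken along the path from $v_i$ to $v_j$. Since $b_k=0$, going from a vertex with $k$ children to its $s$th child contributes an increment over $k-s$ steps. If the path turns at a common ancestor from its $s$th child to its $t$th child, this contributes an increment over $t-s$ steps.

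The total number of steps is $W_i+W_j-2W_u$. Here $v_u$ is that $t$th child, or $u=i$ if $v_i$ is an ancestor of $v_j$. In both cases $i\le u\le j$. The Marcinkiewicz–Zygmund and Minkowski inequalities now give
$$E\big[|L_j-L_i|^{2p}\mid\text{tree}\big]\le C_p(W_i+W_j-2W_u)^p.$$
Also, $L_{i+1}-L_i$ is a single bridge step. Apply Markov's inequality with $p$ large and sum over $i,j$. □

Call $v_i$, and its face, a *hub* if $K_i\ge D$.

LEMMA 4.2. *There is a $c_1>0$ with the following property. Fix $\varepsilon,\eta>0$, let $n^\varepsilon\le D\le n^{1/(\alpha-1)-\varepsilon}$, and put $g=\lceil D^{\alpha-1}\log^2n\rceil$. Then w.o.p., uniformly in $D$:*

(a) *any $g$ consecutive vertices of $T_n$ include a hub;*

(b) *each hub has at least $c_1D$ children that represent faces of degree $2k_0$ adjacent to it;*

(c) *successive hubs are within distance $D^{(\alpha-1)/4}n^\eta$ of each other in $M_n^\bullet$, and every vertex of the map is within this distance of a hub.*

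PROOF. It is enough to estimate probabilities before conditioning on the size of the tree, since the conditioning costs a power of $n$. For (a), a given stretch contains no hub with probability at most $\exp(-g\mu[D,\infty))\le\exp(-c\log^2n)$.

For (b), suppose the $s$th child of a hub has $k_0$ children and $b_s\ge b_{s-1}$. The preceding corner in the contour then has a label no larger than the child's. Labels decrease by at most 1 at each step, so no map edge arrives at the child's corner. The single edge that leaves it therefore separates the face of the hub from the face of the child.

A uniform bridge of length $k\le n$ consists of i.i.d. steps with law $2^{-t-2}$, $t\ge-1$, conditioned on an event of probability at least $cn^{-1/2}$. Without this conditioning, the number of suitable children is Binomial$(k,\mu_{k_0}/2)$. This gives (b) with $c_1=\mu_{k_0}/4$.

For (c), consider a stretch of at most $g$ vertices with no hub. There the steps of $W$ equal the truncated variables $K_t1_{\{K_t<D\}}-1$. Their total drift is at most $CgD^{2-\alpha}\le CD\log^2n$ in absolute value. Since $\alpha>3$, we have $D\le\sqrt g$. Bernstein's inequality shows that w.o.p. $W$ oscillates by at most $C\sqrt g\log^2n$ on all such stretches.

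Apply Lemma 4.1 with $\eta/2$ in place of $\eta$, using its first bound for the step immediately after a hub. The labels then oscillate by at most $Cg^{1/4}n^{\eta/2}\log n$ between successive hubs, before the first hub and after the last. Now (c) follows from (3.1), since $x_*$ is adjacent to a white vertex. □

PROOF OF THEOREM 1. Put $\gamma=(5-\alpha)/16$, so that $(\alpha-1)/4=1-4\gamma$. By (3.3) we may work with $M_n^\bullet$. Take $D=n^\varepsilon$ with $\varepsilon$ small, and $\eta=\varepsilon\gamma$.

By Lemma 4.2(c), successive hubs are joined by paths of length at most $D^{1-3\gamma}$ in the map. Going around each vertex of such a path gives a path in the dual. By (3.6), its length is at most $D^{1-2\gamma}$.

By (b), each hub is the center of a star with $m=\lceil c_1D\rceil$ leaves. These stars are disjoint, because a leaf is not a hub and has only one parent. By (a), there are at least $\lfloor n/g\rfloor$ of them, and this exceeds $2n^{1-\delta}$ when $\varepsilon$ is small. Proposition 1 proves the first assertion.

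For the second, take $D=2^i$, $r=D^6$ and $n=D^{360}$. Let $E_i$ be the event that there is a path from the root vertex with these properties:

- its length is at most $D^{1-3\gamma}$;
- its vertices have degree at most $D^\gamma/2$;
- it ends on a face of degree at most $r/2$ that is adjacent to at least $c_1D$ faces of degree $2k_0$.

For large $i$, the event $E_i$ is determined by $B_r$. Let $n\le s\le n^2$. Lemma 3.2 with $R=D$ shows that a face of $M_s$ of degree more than $r/2$ lies within distance $D$ of the root with probability at most $C/D$. Together with Lemma 4.2, (3.3) and (3.6), this gives $P(M_s\notin E_i)\le C/D$. By Lemma 1.1 and the Borel–Cantelli lemma, $M_\infty\in E_i$ for all large $i$, almost surely.

Thus for all large $i$, the graph $G_\infty$ contains a star with $m_i=\lceil c_12^i\rceil$ leaves whose center is within distance $2^{i(1-2\gamma)}$ of the root. Successive centers are within distance $m_i^{1-\gamma}$. Choose $i_0$ so large that this holds from $i_0$ on and the errors in Lemma 2.2 sum to at most $1/2$. With positive probability, star $i_0$ is lit at time 1. Given this, all later stars are lit in turn with probability at least $1/2$, and the infection survives forever. □

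**5. Upper bound in Theorem 2.** For a set $F$ of vertices of $G_n$, write $\deg(F)$ for the sum of their degrees and $\Delta(F)$ for the largest. The dyadic decomposition below follows the treatment of greedy lattice animals by Cox et al. (1993).

PROPOSITION 3. *If $\alpha>5$, there is a $C_2\ge1$ such that w.o.p. every connected set $F$ of vertices of $G_n$ satisfies*
$$\deg(F)\le C_2\big(|F|+\Delta(F)\log^2n\big).$$

PROOF. Let $S=\deg(F)$. View $F$ as a set of faces of $M_n$, and let $A$ be the union of their boundaries. Then $A$ is connected and has at most $S$ edges.

Put $\eta=(\alpha-5)/5$. For $D$ a power of 2, put $\rho=\lceil D^{1+\eta}\rceil$ and $\ell=\rho+1$. Walk around a spanning tree of $A$ and keep every $\rho$th vertex. This gives a set $U$ as in Proposition 2, with at most $2SD^{-1-\eta}+1$ vertices. Moreover,
$$z\ge cD^{\alpha-1-4(1+\eta)}=cD^\eta.$$
So there is a $C_1$ such that $1+z\ge D^{\eta/2}$ and $C\ell^8\le D^{C_1}$ for all large $D$. Let
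$$J=K\big(SD^{-1-\eta}+\log^2n\big),\qquad K=4(C_1+1)/\eta.$$
By Proposition 2, the probability that some $F$ of total degree $S$ contains at least $J$ vertices of degree at least $2D$ is at most $n^4D^{-\log^2n}$. Hence w.o.p. this happens for no $S\le2n$ and no dyadic $D\in[D_0,n]$, where $D_0$ is a large power of 2.

Grouping degrees into the ranges $[2D,4D)$, we obtain
$$S\le2D_0|F|+\sum_{D_0\le D\le\Delta(F)/2}4DK\big(SD^{-1-\eta}+\log^2n\big).$$
Choose $D_0$ so that $4K\sum_{D\ge D_0}D^{-\eta}\le1/2$. The right side is then at most $2D_0|F|+S/2+4K\Delta(F)\log^2n$. □

To use this, we forbid a vertex to recover before the vertices it has infected. On trees this is the comparison of Bhamidi et al. (2021), and the resulting reversible chain was studied by Puha (1999). We include the short argument for a general locally finite graph. Let $N_k(x)$ count the subtrees with $k$ vertices that contain $x$.

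LEMMA 5.1. *For every $k\ge2$,*
$$P(\xi_t^x\ne\varnothing\text{ for all }t)\le kN_k(x)\lambda^{k-1}.$$
*On a finite graph, the mean extinction time of $\xi^x$ is at most $\sum_{k\ge1}N_k(x)\lambda^{k-1}$.*

PROOF. Define a subtree $\mathcal T_t$, starting from $\{x\}$, as follows. An arrow from $\mathcal T_t$ to an outside vertex adds that edge and vertex. A recovery mark at a leaf other than $x$ removes the leaf. A recovery mark at $x$ empties the tree if $\mathcal T_t=\{x\}$. All other marks are ignored. Each transition preserves the inclusion $\xi_t^x\subset\mathcal T_t$.

Add a transition from $\varnothing$ to $\{x\}$ at rate $\lambda$. The chain is then reversible with respect to $\pi(\mathcal T)=\lambda^{|\mathcal T|}$, where $|\mathcal T|$ is the number of vertices. The formula for the mean return time to $\varnothing$ gives the second claim.

The conductance between $\varnothing$ and $\{x\}$ is $\lambda$. The total conductance between trees of sizes $k-1$ and $k$ is at most $kN_k(x)\lambda^k$. So the chance of reaching size $k$ before $\varnothing$ is at most $kN_k(x)\lambda^{k-1}$. There are only finitely many smaller states, so a chain that never reaches size $k$ hits $\varnothing$. □

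A subtree containing $x$ can be encoded by scanning the half-edges at its vertices, in breadth-first order, and recording which belong to it. Consequently,

$$N_k(x)\le2^{S}\quad\text{if every connected $k$-set containing $x$ has total degree at most $S$.}\tag{5.1}$$

PROOF OF THEOREM 2. Let $\lambda<\lambda_0=4^{-C_2}$, and let $\Delta$ be the maximal degree of $G_n$. Proposition 3, (5.1) and Lemma 5.1 show that w.o.p.
$$E(\tau_n\mid G_n)\le\sum_x\sum_kN_k(x)\lambda^{k-1}\le Cn\,2^{C_2\Delta\log^2n}.$$
By (3.3) and (3.4), $\Delta\le n^{1/(\alpha-1)+\varepsilon}$ with probability tending to 1. Markov's inequality gives the upper bound on $\tau_n$.

For the lower bound, Lemma 4.2(a) and (b) provide a star with $m\ge c_1n^{1/(\alpha-1)-\varepsilon}$ leaves. By Lemma 2.1, it is lit at all integer times up to $e^{cm/2}$ with probability tending to 1.

It remains to treat $G_\infty$. Put $r=\lfloor n^{1/60}\rfloor$ and $k=\lfloor r/(4C_2)\rfloor$. Let $E$ be the event that every set of at most $k$ faces that is connected in the dual and contains the root face has total degree at most $r/2$. The boundaries of such a set form a connected graph through the root vertex, so $E$ is determined by $B_r$.

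Choose $\zeta>0$ with $(1-\zeta)(\alpha-1)>4$, and let $n\le s\le n^2$. By Lemma 3.2, with probability tending to 1 uniformly in $s$, all faces of $M_s$ within distance $r$ of the root have degree at most $2r^{1-\zeta}$. Assume this and the conclusion of Proposition 3.

We verify $E$ by adding the faces of a set one at a time, keeping it connected. If the total degree so far is at most $r/2$, then the next face is within distance $r$ of the root. The enlarged set $F$ therefore has $\Delta(F)\le2r^{1-\zeta}$, and for large $n$
$$\deg(F)\le C_2\big(k+2r^{1-\zeta}\log^2s\big)\le r/2.$$

Lemma 1.1 now gives $P(M_\infty\in E)\to1$. On $E$, the root $o$ of $G_\infty$ has $N_k(o)\le2^{r/2}\le4^{C_2(k+1)}$. By Lemma 5.1, the survival probability averaged over $G_\infty$ is at most
$$P(M_\infty\notin E)+k\,4^{C_2(k+1)}\lambda^{k-1}.$$
This tends to 0, so $\lambda_c(G_\infty)\ge\lambda_0$ almost surely. □

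For triangulations a direct count of subtrees is enough. We cut the map open along the subtree, as in Fredes and Sepúlveda (2020).

PROOF OF THEOREM 3. Let $t_{n,p}$ count the rooted triangulations with a simple boundary of length $p$ and $n$ inner vertices. Krikun's (2007) formula gives
$$t_{n,p}\sim C(p)(12\sqrt3)^nn^{-5/2},\qquad C(p)=\frac{3^{p-2}\,p}{4\sqrt{2\pi}}\binom{2p}{p}.$$
There are $t_{n,1}$ rooted triangulations of the sphere with $n+1$ vertices, and a uniform one converges locally to $\mathbb T$. See Curien and Le Gall (2019) for these facts.

Suppose a subtree with $k\ge1$ edges contains the root edge. Cutting along it gives a triangulation of the $2k$-gon with $n-k$ inner vertices. This triangulation and the plane tree determine the original pair. So the expected number of such subtrees is at most $4^kt_{n-k,2k}/t_{n,1}$.

By rerooting, the same quantity bounds $E[N_{k+1}(o)/\deg(o)]$, where $o$ is the root vertex. Indeed, every subtree counted by $N_{k+1}(o)$ contains an edge leaving $o$. Letting $n\to\infty$ and using Fatou's lemma, we find that in $\mathbb T$
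$$E\frac{N_{k+1}(o)}{\deg(o)}\le\frac{4^kC(2k)}{(12\sqrt3)^kC(1)}\le k(16\sqrt3)^k.$$
If $\lambda<1/(16\sqrt3)$, then $\sum_kkN_k(o)\lambda^k<\infty$ almost surely, and Lemma 5.1 gives extinction. The critical value is finite because $\mathbb T$ contains an infinite path. □

**6. Passage to the infinite map.** We show that a typical edge of a very large map lies well inside a copy of a smaller one.

PROOF OF LEMMA 1.1. Take $N$ large and choose a uniform vertex $V$ of $T_N$. Except when $V=v_N$, this selects an edge of $M_N^\bullet$, which we orient at random and use as the root. A *fringe subtree* consists of a vertex and all its descendants. Let $T'$ be the largest fringe subtree that contains $V$ and has at most $n^2$ edges, if there is one.

*Step 1: $T'$ exists and has at least $n$ edges, with limiting probability at least $1-Cn^{-1/2}$.* The fraction of fringe subtrees of $T_N$ equal to a given tree $t$ tends to $P(T=t)$ [Aldous (1991)]. It follows that the sizes $Y_0<Y_1<\cdots$ of the fringe subtrees of $V$ and its successive ancestors converge to a random walk. Here $Y_0$ has the law of $|T|$. Each increment is 1 plus the total size of $\hat k-1$ independent copies of $T$, where $P(\hat k=k)=k\mu_k$.

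Since $E(\hat k-1)=\sigma^2$ and $E(|T|\wedge y)\le C\sqrt y$, an increment exceeds $y$ with probability at most $Cy^{-1/2}$. The same bound holds for $Y_0$. The expected number of $h$ with $Y_h\le n$ is $E(|T|;|T|\le n)\le C\sqrt n$. Thus the walk misses $[n+1,n^2+1]$ with probability at most $C\sqrt n/n$.

*Step 2: the law of $T'$.* Replacing $T'$ by another labeled tree of the same size preserves its maximality, and Galton–Watson weights factor. So given that $T'$ has $s$ edges, it is distributed as $T_s$ up to a shift of labels, and $V$ is uniform in it. Except with probability $1/(s+1)$, the vertex $V$ selects an edge of the map $M'$ encoded by $T'$. Rooted at that edge, $M'$ has the law of $M_s^\bullet$.

*Step 3: comparison of the maps.* Let $\Gamma$ be the path in $M'$ obtained by starting at the first corner of $T'$ and following successors to the marked vertex. Its corners are those at which the labels of $T'$ reach a new minimum.

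The white vertices of $T'$ other than its root have all their corners in $T'$. An edge whose successor corner is found before the end of $T'$ is drawn in the same way in both maps. Every other edge of $M'$ ends on $\Gamma$. An edge of $M_N^\bullet$ that enters $T'$ from outside also ends at a corner of $\Gamma$.

Hence each vertex at distance at least 2 from $\Gamma$ in $M'$ has the same edges, in the same cyclic order, in both maps. If the root vertex is at distance at least $r+3$ from $\Gamma$, the two balls $B_r$ coincide.

Since $0\le W_i\le s$, Lemma 4.1 gives $|\Gamma|\le s^{2/3}$ w.o.p. By (3.6) and $r\le s^{1/60}$, the number of oriented edges starting within distance $r+2$ of $\Gamma$ is w.o.p. at most
$$Cs^{2/3}(r+3)^4\log^2s\le s^{3/4}.$$
So the balls differ with probability at most $Cs^{-1/4}$.

Combine the three steps, use (3.3) to remove the bias for both $s$ and $N$, and let $N\to\infty$. □
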